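\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Pinch-off for the Muskat Problem]{Finite Time Pinch-off for the Muskat Problem with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the 2D Muskat problem with surface tension can pinch off in finite time. For every viscosity ratio and every density jump, there are periodic interfaces, arbitrarily small in $C^k$ and lying strictly above an impermeable bottom, which reach the bottom at one point at a finite time $T$. Without gravity this gives, by reflection, a free fluid layer which breaks into drops. The thickness of the neck is asymptotic to $c(T-t)^2$. The interface stays bounded in $C^3$ and blows up in $C^{3+\theta}$ for every $\theta>0$. We also prove finite time pinch-off for a bounded Hele-Shaw drop driven by surface tension alone, and for the thin film equation $h_t+(hh_{xxx})_x=0$.
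\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

The Muskat problem governs the interface between two immiscible fluids in a porous medium or in a Hele-Shaw cell. In the stable regime and in infinite depth, small interfaces exist for all time \cite{CCGS} and flatten at the linear rate \cite{PS}. This paper concerns the other possible fate of a solution, a change of topology in finite time. It has been expected since the early 1990s that surface tension can make a neck of fluid pinch off \cite{CDGKSZ,GPS,BBDK,Al,ABB}. We prove that it can.

Let $x\in\T=\R/2\pi\mathbb Z$. The fluids lie above an impermeable bottom $y=0$ and occupy the regions
$$
\Omega^-(t)=\{0<y<f(x,t)\},\qquad \Omega^+(t)=\{y>f(x,t)\}.
$$
Their velocities and pressures are periodic and obey Darcy's law,
$$
\mu^\pm u^\pm+\nabla p^\pm=-(0,g\rho^\pm),\qquad \nabla\cdot u^\pm=0 .
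$$
Here $\mu^->0$ and $\mu^+\ge0$ are the viscosities, $\rho^\pm$ are the densities and $g\geq 0$ is gravity. The interface moves with the normal velocity of both fluids. Across it $p^+-p^-=\sigma f_{xx}(1+f_x^2)^{-3/2}$, where $\sigma>0$ is the surface tension. Put
$$
\mu=\mu^+/\mu^-\ge0,\qquad \gamma=g(\rho^--\rho^+)/\sigma\in\R .
$$
After a change of the time unit, $u^\pm=\nabla\phi^\pm$ and the problem reads
\begin{equation}\label{muskat}
\begin{cases}
\Delta\phi^\pm=0 & \text{in }\Omega^\pm(t),\\
f_t=\phi^\pm_y-f_x\phi^\pm_x & \text{on } y=f,\\
\phi^--\mu\phi^+=f_{xx}(1+f_x^2)^{-3/2}-\gamma f & \text{on } y=f,
\end{cases}
\end{equation}
with $\phi^-_y=0$ on $y=0$ and $\phi^+\to0$ as $y\to\infty$. The gravitationally stable regime is $\gamma>0$. The case $\mu=0$ is the one-phase problem, in which $\phi^+$ does not affect the motion. When $\gamma=0$, reflection across $y=0$ turns \eqref{muskat} into the problem of a free layer $\{|y|<f\}$ with the second fluid on both sides.

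We also study a bounded drop $\Omega(t)\subset\R^2$ of viscous fluid surrounded by air. If $\kappa$ is the curvature of $\partial\Omega$, positive for a disk, and $V$ is the outward normal velocity, then
\begin{equation}\label{drop}
\Delta\phi=0\ \text{ in }\Omega(t),\qquad \phi=-\kappa,\quad V=\partial_n\phi\ \text{ on }\partial\Omega(t).
\end{equation}
Finally, the lubrication approximation of \eqref{muskat} is the thin film equation
\begin{equation}\label{film}
h_t+\big(h(h_{xxx}-\gamma h_x)\big)_x=0 .
\end{equation}
We will construct solutions of \eqref{muskat}, \eqref{drop} and \eqref{film} which pinch off in finite time.

\section{Main Results}

We fix some notation and recall the local theory. We then state the results, compare them with earlier work and describe the proof.

\subsection{Notation}
We identify $\T$ with $[-\pi,\pi]$ and write $\|\cdot\|_p$ for the norm of $L^p(\T)$. For periodic $v$ we will use the interpolation inequality
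\begin{equation}\label{GN}
\|v_x\|_\infty\lesssim\|v\|_2^{1/4}\|v_{xx}\|_2^{3/4}.
\end{equation}
Points and vectors of the plane are identified with complex numbers, and we set $\partial=\frac12(\partial_x-i\partial_y)$ and $\db=\frac12(\partial_x+i\partial_y)$. The Jacobian of a complex valued function $G$ is
\begin{equation}\label{jac}
\det\nabla G=\tfrac12|\nabla G|^2-2|\db G|^2 .
\end{equation}
We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$, and $A\approx B$ when $A$ and $B$ are comparable. These constants never depend on time or on the thickness of the neck.

\subsection{Main theorem}
Problems \eqref{muskat} and \eqref{drop} are quasilinear parabolic equations of third order. For \eqref{muskat} the principal part is $f_t+(1+\mu)^{-1}(1+f_x^2)^{-3/2}|\partial_x|^3f$, and the bottom contributes only lower order terms while $f>0$. We use the standard local theory in the following form. See \cite{ES} for \eqref{drop}, \cite{EM,MP,Ng} for graphs and rigid boundaries, and \cite{PrS} for the general method.

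\begin{thm}\label{local}
Every positive $f_0\in C^\infty(\T)$ generates a unique maximal positive solution $f\in C^\infty(\T\times[0,T))$ of \eqref{muskat}. The time $T$ is lower semicontinuous in $f_0$, and on compact time intervals $f$ depends continuously on $f_0$ in $C^\infty$. If $T<\infty$, then $\inf f=0$ or $\sup_{t<T}\|f(t)\|_{C^3}=\infty$.

The same holds for \eqref{drop}, where a solution continues as long as its boundary is uniformly embedded and bounded in $C^3$.
\end{thm}

Our main result is that the first alternative occurs, and that it occurs without the second.

\begin{thm}\label{mainthm}
Let $\mu\ge0$, $\gamma\in\R$, $k\in\mathbb N$ and $\eta>0$. There is an even, strictly positive $f_0\in C^\infty(\T)$ with $\|f_0\|_{C^k}<\eta$ such that the solution of \eqref{muskat} has a finite maximal time $T$. For some $c>0$ it satisfies
\begin{equation}\label{rate}
f(0,t)=(c+o(1))(T-t)^2\ \text{ as }t\to T,\qquad f(x,t)-f(0,t)\approx x^2 .
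\end{equation}
The fluid velocity is bounded up to time $T$, and for $0<\theta\le1$,
\begin{equation}\label{norms}
\|f(t)\|_{C^3}\lesssim1,\qquad \|f(t)\|_{C^{3+\theta}}\gtrsim(T-t)^{-\theta}.
\end{equation}
\end{thm}

For $\gamma=0$, the connected layer $\{|y|<f\}$ thus becomes a periodic row of drops at time $T$. Adding a horizontal variable on which nothing depends gives the same singularity in 3D. Neither walls nor periodicity are needed for pinch-off, as the next theorem shows.

\begin{thm}\label{dropthm}
There is a smooth, bounded, simply connected domain $\Omega_0\subset\R^2$, symmetric in both axes, whose evolution under \eqref{drop} has a finite maximal time $T$. Near the origin $\Omega(t)=\{|y|<f(x,t)\}$, where $f$ satisfies \eqref{rate} and \eqref{norms}. As $t\to T$, the boundary converges in $C^2$ to a curve which encloses two drops touching only at the origin.
\end{thm}

Our estimates are uniform in the lubrication limit, and this has the following consequence.

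\begin{cor}\label{filmcor}
For every $\gamma\in\R$ there are $T<\infty$ and a smooth positive solution of \eqref{film} on $\T\times[0,T)$ with $\min_x h(x,t)=h(0,t)\approx(T-t)^2$.
\end{cor}

The thin film equation was proposed as a model of Hele-Shaw pinch-off in \cite{CDGKSZ,GPS}. Finite time singularities, including symmetric ones with a locally parabolic neck, were then studied by numerics and matched asymptotics in \cite{BBDK,ABB}. Almgren \cite{Al} gave numerical evidence for the breakup of a drop under \eqref{drop}. The closest rigorous result that we know is that of Constantin, Elgindi, Nguyen and Vicol \cite{CENV}. They proved that \eqref{film} with $\gamma=0$, forced by a large enough boundary pressure, pinches off in either finite or infinite time. For the equation $h_t+(h^nh_{xxx})_x=0$, positivity is preserved when $n\ge7/2$ and can be lost when $n<1/2$ \cite{BF,BBDK,BBD}. The Hele-Shaw exponent is $n=1$. We are not aware of an earlier proof of finite time pinch-off for any of \eqref{muskat}, \eqref{drop} and \eqref{film}.

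With surface tension, local well-posedness is known for rough data \cite{Ng,CHN}, and global solutions are known near circles, spheres and flat interfaces \cite{CP,GGPS,GGHPS,DK}. Without surface tension, interfaces can overturn and then lose regularity \cite{CCFGL,CCFG}. In that setting Zlato\v s \cite{Z} obtained singularities in the stable regime from small data which already touch the bottom. Gancedo and Strain \cite{GS} proved that, without surface tension, two interfaces cannot collide while their curvature is controlled. By \eqref{norms}, this principle fails when surface tension is present.

We find our solutions by adjusting one parameter in the data. We do not claim that they are stable, or that the rate in \eqref{rate} is the generic one.

\subsection{Strategy of proof}
The idea is to look for a grazing contact, in which the neck thickness $a(t)=h(0,t)$ and its derivative vanish at the same time. We explain it for even solutions of \eqref{film} with $\gamma=0$. Write
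$$
w=h_t,\qquad z=h_{tt},\qquad q=hh_{xxx},\qquad r=(a+x^2)^{1/2}.
$$
Suppose that $h\approx r^2$, that $-a'\approx\sqrt a$, and that $w_x$ and $z$ are bounded. Since $q=-\int_0^xw$, we have $|w|\lesssim r$, $|q|\lesssim r^2$ and $|q_t|\lesssim r$. Therefore $|h_{xxx}|\lesssim1$ and $|w_{xxx}|\lesssim 1/r$. Differentiating the equation twice in time gives
$$
z_t+(q_{tt})_x=0,\qquad q_{tt}=hz_{xxx}+2ww_{xxx}+zh_{xxx}=hz_{xxx}+O(1).
$$
It follows that
$$
\frac{d}{dt}\int z_x^2\,dx+\int \frac{q_{tt}^2}{h}\,dx\lesssim\int\frac{dx}{h}\lesssim\frac1{\sqrt a}.
$$
The time integral of the right side diverges, but only like $\log(1/a)$. By interpolation, $z$ then hardly changes in the short time which the neck needs to close. Hence $a''$ stays close to $1$ if it starts there. In that case $-a'/\sqrt a$ is repelled from $\sqrt2$, and a shooting argument finds a solution for which this ratio stays between $1$ and $2$. For that solution $\sqrt a$ reaches zero in finite time.

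For the full problem we differentiate the complex potential twice along a vector field that follows the interface. The result is not holomorphic, but its $\db$ derivative has the same size as the error above. Formula \eqref{jac} then gives the same energy inequality.

Several tools are borrowed. Estimating time derivatives first and recovering space derivatives from the equation is common in degenerate free boundary problems, as in \cite{CS}. The interpolation in time is the one that Bernis and Friedman \cite{BF} applied to $h$ itself. The shooting argument is Wa\.zewski's principle \cite{W}. The lubrication limit was justified in \cite{GO,MP}, and we prove the elementary version of it that we need.

\subsection{Outline of the rest of the article}
Section \ref{sec.est} contains estimates which are uniform in the thickness of the neck. In Section \ref{sec.layer} we close these estimates, construct the initial data and prove Theorem \ref{mainthm} and Corollary \ref{filmcor}. Section \ref{sec.drop} proves Theorem \ref{dropthm}.

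\section{Estimates in a Thin Neck}\label{sec.est}

Let $0<\eps\le 1$. We write $f(x,t)=\eps h(x,\eps t)$, use the slow time, and divide the potentials by $\eps$. The regions $\Omega^\pm$ are now separated by $y=\eps h$.

We consider only even solutions. Then $\phi^\pm$ is even in $x$ and has a periodic harmonic conjugate $\psi^\pm$ which is odd in $x$. The functions $F^\pm=\phi^\pm+i\psi^\pm$ are holomorphic, $\psi^-$ vanishes on $y=0$, and $F^+$ decays exponentially with all its derivatives. System \eqref{muskat} becomes
\begin{equation}\label{sys}
h_t+q_x=0,\qquad \psi^\pm=\eps q\quad\text{and}\quad\phi^--\mu\phi^+=P\quad\text{on }y=\eps h .
\end{equation}
Here the flux $q$ is odd, and
\begin{equation}\label{P}
P=\partial_x(\ell_\xi)-\ell_h,\qquad \ell(h,\xi)=\eps^{-2}\sqrt{1+\eps^2\xi^2}+\tfrac12\gamma h^2,
\end{equation}
where the derivatives of $\ell$ are evaluated at $\xi=h_x$. On bounded sets these derivatives are bounded uniformly in $\eps$, and $\ell_{\xi\xi}\approx1$.

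As above, let $a=h(0,t)$, $w=h_t$, $z=h_{tt}$ and $r=(a+x^2)^{1/2}$. Fix $M\ge1$. Throughout this section we work at times when
\begin{equation}\label{H}
0<a\le1,\quad |a'|\le2\sqrt a,\quad h-a\ge \frac{x^2}{M},\quad \|h_{xx}\|_\infty,\ \|w_x\|_\infty,\ \|z\|_\infty\le M .
\end{equation}
Implicit constants depend only on $M,\mu,\gamma$, and $\eps$ is small in terms of the same quantities. By parity and $q=-\int_0^xw$, we obtain from \eqref{H} that
\begin{equation}\label{sizes}
h\approx r^2,\qquad |h_x|+|w|+|q_t|\lesssim r,\qquad |q|\lesssim r^2,\qquad \int_\T\frac{dx}{r^2}\le\frac{\pi}{\sqrt a}.
\end{equation}

\subsection{The Velocity}

\begin{lemma}\label{velocity}
We have $|(F^-)'|\lesssim1$, $|(F^+)'|\lesssim\eps$ and
\begin{equation}\label{third}
h_{xxx}=q/h+\gamma h_x+O(\eps).
\end{equation}
In particular $\|h_{xxx}\|_\infty\lesssim1$.
\end{lemma}

\begin{proof}
Let $m=q/h$. By \eqref{H} and \eqref{sizes}, $|\partial_x^jm|\lesssim r^{-j}$ for $j=0,1,2$. The function $e=\psi^--ym$ vanishes on $\partial\Omega^-$, and $|\Delta e|=|ym_{xx}|\lesssim\eps$. The function $B=y(\eps h-y)$ also vanishes on $\partial\Omega^-$, and $\Delta B=-2+\eps yh_{xx}\le-1$. The maximum principle gives $|e|\lesssim\eps B$, so $|\nabla e|\lesssim\eps^2$ on $\partial\Omega^-$. Thus
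$$
(F^-)'=\psi^-_y+i\psi^-_x=m+O(\eps)\quad\text{on }\partial\Omega^-,
$$
and $|(F^-)'|\lesssim1$ in $\Omega^-$ by the maximum modulus principle.

In the upper fluid $|\psi^+|\le\eps\|q\|_\infty$. Put $d=y-\eps h$. On the strip $0<d<1$, the function $\psi^+-\eps q(x)$ and its Laplacian are $O(\eps)$, and the function vanishes at $d=0$. Since $\Delta(d(2-d))\le-1$, we get $|\psi^+-\eps q|\lesssim\eps d$. Hence $|(F^+)'|\lesssim\eps$ on the interface, and therefore in $\Omega^+$.

Differentiating the last condition of \eqref{sys} along the interface now gives $P_x=m+O(\eps)$. On the other hand, $P_x=(1+O(\eps^2))h_{xxx}-\gamma h_x+O(\eps^2)$. This proves \eqref{third}.
\end{proof}

\subsection{The First Time Derivative}
We need a trace inequality which survives the closing of the neck.

\begin{lemma}\label{trace}
For $v\in C^1(\overline{\Omega^-})$ we have
$$
\inf_{c\in\R}\int_\T|v(x,\eps h)-c|^2dx\lesssim\frac1\eps\int_{\Omega^-}|\nabla v|^2 .
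$$
\end{lemma}

\begin{proof}
Let $\bar v(x)=\int_0^1v(x,s\eps h(x))\,ds$. By the Cauchy--Schwarz inequality,
$$
|v(x,\eps h)-\bar v|^2\le\eps h\int_0^{\eps h}|\nabla v|^2dy,\qquad
h|\bar v'|^2\lesssim\frac1\eps\int_0^{\eps h}|\nabla v|^2dy .
$$
Take $c=\bar v(\pm\pi)$. Integration by parts gives $\int(\bar v-c)^2=-2\int x(\bar v-c)\bar v'$. Hence $\int(\bar v-c)^2\le4\int x^2|\bar v'|^2\le 4M\int h|\bar v'|^2$, and the lemma follows.
\end{proof}

Let $\chi(y)$ be a smooth cutoff, equal to $1$ for $y\le1$ and to $0$ for $y\ge2$. Define the vertical vector field
$$
b=iy\,w/h\ \text{ in }\Omega^-,\qquad b=i\eps\chi w\ \text{ in }\Omega^+,
$$
and let $D=\partial_t+b\cdot\nabla$. On the interface and on the bottom, the trace of $DG$ is the time derivative of the trace of $G$. We compute $Db=iyz/h$ in $\Omega^-$ and $Db=i\eps\chi z+i\eps^2\chi\chi'w^2$ in $\Omega^+$. Therefore
\begin{equation}\label{b}
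\begin{aligned}
|\nabla b|&\lesssim r^{-1},& |\nabla Db|&\lesssim r^{-2}+|z_x| &&\text{in }\Omega^-,\\
|\nabla b|&\lesssim \eps,& |\nabla Db|&\lesssim \eps(1+|z_x|) &&\text{in }\Omega^+,
\end{aligned}
\end{equation}
and $b=0$ for $y\ge2$. For holomorphic $F$ we have
$$
DF=F_t+bF',\qquad D^2F=F_{tt}+2bF_t'+b^2F''+(Db)F'.
$$
Since $\partial DF=F_t'+bF''+(\partial b)F'$, it follows that
\begin{equation}\label{dbar}
\db DF=(\db b)F',\qquad \db D^2F=2(\db b)\big(\partial DF-(\partial b)F'\big)+(\db Db)F' .
\end{equation}

\begin{lemma}\label{first}
We have
\begin{equation}\label{DF}
\frac1\eps\int_{\Omega^-}|\nabla DF^-|^2\lesssim1,\quad
\frac1\eps\int_{\Omega^-}\frac{|\nabla DF^-|^2}{r^2}\lesssim\frac1{\sqrt a},\quad
\int_{\Omega^+}|\nabla DF^+|^2\lesssim\eps^2 .
\end{equation}
Moreover $\|w_{xx}\|_2\lesssim1$.
\end{lemma}

\begin{proof}
Let $G=DF^--iyq_t/h$ and $v=\im G$. Then $v=0$ on $\partial\Omega^-$. By \eqref{sizes} we have $|\nabla(yq_t/h)|\lesssim1/r$. Together with \eqref{b}, \eqref{dbar} and Lemma \ref{velocity}, this gives $|\db G|\lesssim1/r$. Define
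$$
R=\nabla v-(-\partial_y,\partial_x)\re G,\qquad\text{so that}\qquad |R|=2|\db G|,\quad \Delta v=\nabla\cdot R .
$$
Test the last equation with $vh^{-j}$, for $j\in\{0,1\}$. We obtain
$$
\int|\nabla v|^2h^{-j}\le\int|R||\nabla v|h^{-j}+\int\big(|\nabla v|+|R|\big)\frac{|h_x||v|}{h}\,h^{-j}.
$$
On each vertical segment, $\int v^2dy\le\eps^2h^2\int v_y^2dy$. The last term therefore carries a small factor $\eps\|h_x\|_\infty$. After absorbing it we find
$$
\frac1\eps\int_{\Omega^-}|\nabla v|^2h^{-j}\lesssim\frac1\eps\int_{\Omega^-}r^{-2}h^{-j}\approx\int_\T r^{-2j}dx .
$$
As $|\nabla DF^-|\lesssim|\nabla v|+1/r$, the first two bounds in \eqref{DF} follow.

For the third we argue in the same way, with $j=0$ and $G=DF^+-i\eps\chi q_t$. Here $\db G$ and $\nabla(\eps\chi q_t)$ are $O(\eps)$ and vanish for $y\ge2$.

Finally, $P_t=\re DF^--\mu\re DF^+$ on the interface. Apply Lemma \ref{trace} to the first term, and the usual trace and Poincar\'e inequalities on $\{\eps h<y<\eps h+1\}$ to the second. This shows that $P_t$ is within $O(1)$ of a constant in $L^2(\T)$. By \eqref{P} its mean is $O(1)$, so $\|P_t\|_2\lesssim1$. Since $P_t=\ell_{\xi\xi}w_{xx}+O(1)$, the last claim follows.
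\end{proof}

\subsection{The Second Time Derivative}
We can now prove the main estimate.

\begin{prop}\label{energy}
On any time interval where \eqref{H} holds, there are a function $E(t)\approx1+\|z_x\|_2^2$ and constants $c,C>0$, depending only on $M,\mu,\gamma$, such that
\begin{equation}\label{E}
E'+c\|q_{tt}\|_2^2\le C\big(a^{-1/2}+E\big).
\end{equation}
\end{prop}

\begin{proof}
By the chain rule,
$$
\partial_t^2\ell_\xi=\ell_{\xi\xi}z_x+\ell_{\xi h}z+R_1,\qquad
\partial_t^2\ell_h=\ell_{\xi h}z_x+\ell_{hh}z+R_2,
$$
where $R_1$ and $R_2$ are smooth functions of $h,h_x,w,w_x$. We keep $\ell_{\xi h}$, which is zero here, for use in Section \ref{sec.drop}. Set
$$
E=C_0+\int_\T\Big(\tfrac12\ell_{\xi\xi}z_x^2+\ell_{\xi h}zz_x+\tfrac12\ell_{hh}z^2+R_1z_x+R_2z\Big)dx .
$$
For a large constant $C_0$ we have $E\approx1+\|z_x\|_2^2$. The time derivatives of $\ell_{\xi\xi},\ell_{\xi h},\ell_{hh}$ are $O(1)$, and those of $R_1,R_2$ are $O(1+|z_x|)$. Hence
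\begin{equation}\label{E1}
E'=-\int_\T P_{tt}z_t\,dx+O(E).
\end{equation}

Let $G^\pm=D^2F^\pm$. On the bottom $\im G^-=0$. On the interface $\im G^\pm=\eps q_{tt}$ and $\re G^--\mu\re G^+=P_{tt}$. Since $z_t=-\partial_xq_{tt}$, Green's formula gives
$$
\int_{\Omega^\pm}\det\nabla G^\pm=\oint_{\partial\Omega^\pm}\re G^\pm\,d(\im G^\pm)=\mp\,\eps\int_\T\re G^\pm\,z_t\,dx .
$$
Using \eqref{jac}, we conclude that
\begin{equation}\label{E2}
\int_\T P_{tt}z_t\,dx\ge\frac1{2\eps}\int_{\Omega^-}|\nabla G^-|^2-\frac2\eps\int_{\Omega^-}|\db G^-|^2-\frac{2\mu}\eps\int_{\Omega^+}|\db G^+|^2 .
\end{equation}

By \eqref{b}, \eqref{dbar} and Lemma \ref{velocity},
$$
|\db G^-|\lesssim r^{-1}|\nabla DF^-|+r^{-2}+|z_x|,\qquad
|\db G^+|\lesssim\eps|\nabla DF^+|+\eps^2(1+|z_x|),
$$
and $\db G^+=0$ for $y\ge2$. Also $\eps^{-1}\int_{\Omega^-}r^{-4}=\int_\T hr^{-4}dx\lesssim a^{-1/2}$. So by \eqref{DF} the last two terms of \eqref{E2} are $O(a^{-1/2}+E)$.

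Lastly, $\eps q_{tt}=\int_0^{\eps h}\partial_y\im G^-dy$, which gives
\begin{equation}\label{E3}
\|q_{tt}\|_2^2\lesssim\int_\T\frac{q_{tt}^2}{h}\,dx\le\frac1\eps\int_{\Omega^-}|\nabla G^-|^2 .
\end{equation}
Combining \eqref{E1}, \eqref{E2} and \eqref{E3} proves \eqref{E}.
\end{proof}

\section{Pinch-off of a Layer}\label{sec.layer}

We first show that any suitable path of initial data contains a datum which pinches off. We then construct such a path.

\subsection{The Shooting Argument}
Let $K\ge1$. We call a smooth, even, positive function $h_0$ \emph{$K$-admissible} if its solution satisfies, at $t=0$,
\begin{equation}\label{adm}
h-a\ge\frac{x^2}{K},\qquad \|h_{xx}\|_\infty,\ \|w_x\|_\infty,\ \|z\|_\infty,\ \|z_x\|_2\le K,\qquad |a''-1|\le\frac18 .
\end{equation}
Write $a_0=a(0)$, and define
$$
\lambda(t)=-\frac{a'(t)}{\sqrt{a(t)}} .
$$

\begin{lemma}\label{boot}
There are $a_*,\eps_*>0$, depending only on $K,\mu,\gamma$, with the following property. Let $\eps\le\eps_*$, and let $h_0$ be $K$-admissible with $a_0\le a_*$. If the solution exists and satisfies $1\le\lambda\le2$ on $[0,t_1]$, then on this interval \eqref{H} holds with $M=2K$, and $|a''-1|\le1/4$.
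\end{lemma}

\begin{proof}
Since $(\sqrt a)'=-\lambda/2$, the function $a$ decreases and $t_1\le2\sqrt{a_0}$. Let
$$
N(t)=\|h_{xx}(t)-h_{xx}(0)\|_\infty+\|w_x(t)-w_x(0)\|_\infty+\|z(t)-z(0)\|_\infty .
$$
The bound $N\le1/(8K)$ implies both conclusions of the lemma; for the lower bound on $h-a$, integrate $h_{xx}(t)-h_{xx}(0)$ twice from $x=0$. By continuity, it suffices to assume this bound on $[0,t_2]\subset[0,t_1]$ and to prove that $N\lesssim a_0^{1/16}$ there.

As $\lambda\ge1$, we have $a^{-1/2}\le-a'/a$. Proposition \ref{energy} and Gronwall's inequality give
\begin{equation}\label{log}
\|z_x(t)\|_2^2+\int_0^t\|q_{tt}\|_2^2\,d\tau\lesssim1+\log\frac{a_0}{a(t)} .
\end{equation}
For $j\ge0$, let $I_j\subset[0,t_2]$ be the interval on which $4^{-j-1}a_0\le a\le4^{-j}a_0$. Its length is at most $2^{-j}\sqrt{a_0}$. For $s,t\in I_j$ we have $z(t)-z(s)=-v_x$, where $v=\int_s^tq_{tt}\,d\tau$. By \eqref{log},
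$$
\|v\|_2\lesssim|I_j|^{1/2}(1+j)^{1/2},\qquad \|v_{xx}\|_2\lesssim(1+j)^{1/2}.
$$
Then \eqref{GN} yields
\begin{equation}\label{osc}
\|z(t)-z(s)\|_\infty\lesssim a_0^{1/16}\,2^{-j/8}(1+j)^{1/2},\qquad s,t\in I_j .
\end{equation}
Summing over $j$, we obtain $\|z(t)-z(0)\|_\infty\lesssim a_0^{1/16}$.

Next take $v=w(t)-w(0)$ or $v=h_x(t)-h_x(0)$. In both cases $\|v\|_2\lesssim t\lesssim\sqrt{a_0}$ by \eqref{H}, and $\|v_{xx}\|_2\lesssim1$ by Lemmas \ref{velocity} and \ref{first}. By \eqref{GN}, the other two terms of $N$ are $O(a_0^{1/8})$.
\end{proof}

\begin{prop}\label{shoot}
After decreasing $a_*$ and $\eps_*$, the following holds for $\eps\le\eps_*$. Consider a path of $K$-admissible data with $a_0\le a_*$ which is continuous in $C^\infty(\T)$. Suppose that $\lambda(0)<1$ at one end and $\lambda(0)>2$ at the other. Then some datum on the path has a maximal time $T\in[\sqrt{a_0},2\sqrt{a_0}]$, and its solution satisfies
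\begin{equation}\label{arate}
\tfrac14(T-t)^2\le a(t)\le(T-t)^2 .
\end{equation}
This solution obeys \eqref{H} with $M=2K$ on $[0,T)$, and \eqref{rate} and \eqref{norms} hold for $h$.
\end{prop}

\begin{proof}
Let $\mathcal S_-$ be the set of parameters on the path for which there is a time $t\geq 0$ with $\lambda(t)<1$ and $\lambda<2$ on $[0,t]$. Let $\mathcal S_+$ be the set for which there is a time $t\geq 0$ with $\lambda(t)>2$ and $\lambda>1$ on $[0,t]$. These sets are disjoint and each contains one end of the path. They are open by Theorem \ref{local}. Hence some parameter belongs to neither, and we consider its solution. It has $1\le\lambda(0)\le2$.

Suppose that $\lambda$ takes the value $1$ or $2$, and let $t_1$ be the first time that it does. By Lemma \ref{boot}, $|a''(t_1)-1|\le1/4$. We compute
$$
\lambda'=\frac{1}{\sqrt a}\Big(\frac{\lambda^2}{2}-a''\Big).
$$
Thus $\lambda'(t_1)<0$ if $\lambda(t_1)=1$, and $\lambda'(t_1)>0$ if $\lambda(t_1)=2$. The parameter would then lie in $\mathcal S_-$ or in $\mathcal S_+$. We conclude that $1<\lambda<2$ on the whole maximal interval $[0,T)$, and in particular $T\le2\sqrt{a_0}$.

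By Lemmas \ref{boot} and \ref{velocity}, \eqref{H} holds on $[0,T)$ and $h$ is bounded in $C^3$. Theorem \ref{local} then forces $a=\min h\to0$ as $t\to T$. Integrating $(\sqrt a)'=-\lambda/2$ back from $T$ gives \eqref{arate} and $T\ge\sqrt{a_0}$. We also have $a'\to0$. By \eqref{osc}, $a''$ has a limit at $T$, which lies in $[3/4,5/4]$. This proves \eqref{rate}.

It remains to prove the lower bound in \eqref{norms}. Since $w_x(0,t)=0$ and $\|w_{xx}\|_2\lesssim1$, we have $w=a'+O(|x|^{3/2})$. At $x=\sqrt a$ we therefore find
$$
q=\lambda a+O(a^{5/4})\ge a/2,\qquad h\le(1+K)a .
$$
By \eqref{third}, $h_{xxx}(\sqrt a,t)\gtrsim1$ if $a_*$ and $\eps_*$ are small, while $h_{xxx}(0,t)=0$ by parity. Hence $\|h\|_{C^{3+\theta}}\gtrsim a^{-\theta/2}\ge(T-t)^{-\theta}$.
\end{proof}

\subsection{The Initial Data}\label{sec.data}
The conditions \eqref{adm} concern time derivatives of the solution, so the data have to be prepared. For \eqref{film} this leads to a system of ordinary differential equations. Given $a>0$ and $\lambda_0\in[0,3]$, consider
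\begin{equation}\label{ode}
Q'=-W,\qquad H'''=\gamma H'+\frac QH,\qquad W'''=\gamma W'-\frac xH-\frac{WQ}{H^2},
\end{equation}
with the following values at $x=0$:
$$
Q=0,\qquad (H,H',H'')=(a,0,2),\qquad (W,W',W'')=(-\lambda_0\sqrt a,\,0,\,-\log\sqrt a).
$$
The functions $H$ and $W$ are even, and $Q$ is odd.

\begin{lemma}\label{odelemma}
There is $\delta_0\in(0,1/2)$ such that for $0<a\le\delta_0^2$ and $\lambda_0\in[0,3]$ the solution exists on $|x|\le\delta_0$. There it satisfies
$$
|H''-2|\le1,\qquad |W'|\le|x|^{1/2},\qquad |H'''|+|W''+\log r|\lesssim1,
$$
uniformly in $a$ and $\lambda_0$.
\end{lemma}

\begin{proof}
The first two bounds hold near $x=0$. Assume that they hold on $[0,x_1]$, where $x_1\le\delta_0$. On this interval,
$$
H\approx r^2,\qquad |W|\lesssim\sqrt a+x^{3/2},\qquad |Q|\lesssim x(\sqrt a+x^{3/2}).
$$
Hence $|H'''|\lesssim1$, so that $|H''-2|\lesssim x$ and $|H-r^2|\lesssim x^3$. Next,
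$$
(W''+\log r)'=\gamma W'+\frac{x(H-r^2)}{Hr^2}-\frac{WQ}{H^2}=O\Big(1+\frac{ax}{r^4}\Big).
$$
Since $\int_0^\infty axr^{-4}dx=1/2$ and $W''+\log r$ vanishes at $x=0$, we get $|W''+\log r|\lesssim1$. As $x\le r\le1$, this gives $|W'|\lesssim x(1+|\log x|)$. For small $\delta_0$ both assumed bounds are improved, and the lemma follows by continuity.
\end{proof}

Fix an even $h_*\in C^\infty(\T)$ which equals $x^2$ for $|x|\le2$ and is positive for $x\ne0$. Fix an even cutoff $0\le\zeta\le1$ which equals $1$ on $|x|\le\delta_0/2$ and is supported in $|x|<\delta_0$. Our data are
\begin{equation}\label{data}
h_0=a+\zeta(H-a)+(1-\zeta)h_* .
\end{equation}
They depend continuously on $\lambda_0$ in $C^\infty(\T)$, and $h_0-a\approx x^2$. On $|x|\ge\delta_0/4$, every derivative of $h_0$ is bounded uniformly in $a$ and $\lambda_0$, by \eqref{ode} and Lemma \ref{odelemma}.

Let us compute the time derivatives of $h_0$ under \eqref{film}. On $|x|\le\delta_0/2$ the flux is $H(H'''-\gamma H')=Q$, so $w=W$. The time derivative of the flux is
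$$
W(H'''-\gamma H')+H(W'''-\gamma W')=-x,
$$
so $z=1$ there. Consequently there is $K_0\geq 1$, independent of $a$ and $\lambda_0$, such that under \eqref{film} the datum \eqref{data} is $K_0$-admissible, with $a''(0)=1$ and $\lambda(0)=\lambda_0$.

To transfer this to \eqref{sys}, let $q^\eps[h]$ be the flux that \eqref{sys} assigns to an even positive function $h$, and let $q^0[h]=h(h_{xxx}-\gamma h_x)$.

\begin{lemma}\label{limit}
Let $I$ be a compact interval and let $\eps_n\to0$. Suppose that the functions $h_n(x,s)$ are even in $x$ and converge in $C^\infty(\T\times I)$ to a positive function $h$. Then $q^{\eps_n}[h_n]\to q^0[h]$ in $C^\infty(\T\times I)$.
\end{lemma}

\begin{proof}
We drop the index $n$. By the Cauchy--Riemann equations, the derivative of the last condition in \eqref{sys} is
$$
(\partial_y-\eps h_x\partial_x)(\psi^--\mu\psi^+)=P_x\quad\text{on }y=\eps h .
$$
Set $y=\eps hY$ for $0<Y<1$ and $y=\eps h+Y-1$ for $Y>1$, and write $\psi^\pm=\eps\Psi(x,Y)$. Then $q=\Psi(\cdot,1)$. For all test functions $v$ which vanish at $Y=0$,
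\begin{equation}\label{weak}
\mathcal B(\Psi,v)=\int_\T P_x\,v(x,1)\,dx ,
\end{equation}
where $\mathcal B$ is the symmetric bilinear form with
$$
\mathcal B(v,v)=\iint_{Y<1}\Big(\frac{v_Y^2}{h}+\eps^2h\Big(v_x-\frac{Yh_x}{h}v_Y\Big)^2\Big)+\mu\eps\iint_{Y>1}\big(v_Y^2+(v_x-\eps h_xv_Y)^2\big).
$$
Uniformly in $n$, this is comparable to
$$
\|v\|_\eps^2=\iint_{Y<1}(v_Y^2+\eps^2v_x^2)+\mu\eps\iint_{Y>1}|\nabla v|^2 .
$$
The forms obtained by differentiating the coefficients of $\mathcal B$ in $x$ and $s$ are uniformly bounded with respect to $\|\cdot\|_\eps$. Also $\|v(\cdot,1)\|_2\le\|v\|_\eps$.

Apply $\partial_x^j\partial_s^l$ to \eqref{weak} and test with $\partial_x^j\partial_s^l\Psi$. Induction on $j+l$ gives $\|\partial_x^j\partial_s^l\Psi\|_\eps\lesssim_{j,l}1$. Thus $q$ is bounded in $C^\infty(\T\times I)$.

To identify the limit, take $v=v_0(x)\min\{Y,(2-Y)_+\}$ in \eqref{weak}, with $v_0$ smooth. This gives $\int(q/h-P_x)v_0\,dx=O(\eps^{1/2})$. Since $P_x\to h_{xxx}-\gamma h_x$, the only limit point of $q$ is $q^0[h]$.
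\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
Take $K=2K_0$ and fix $a\le\min\{a_*,\delta_0^2\}$. This is possible because $K_0$ does not depend on $a$, and $a_*$ does not depend on $\eps$. Under \eqref{sys}, the first two time derivatives of the datum \eqref{data} are
$$
w^\eps=-\partial_xq^\eps[h_0],\qquad z^\eps=-\partial_x\partial_s\,q^\eps[h_0+sw^\eps]\big|_{s=0}.
$$
Apply Lemma \ref{limit} first to $h_0$, and then to $h_0+sw^\eps$ for small $|s|$. It shows that, as $\eps\to0$, the functions $w^\eps$ and $z^\eps$ converge in $C^\infty(\T)$ to the corresponding quantities for \eqref{film}. By compactness the convergence is uniform in $\lambda_0\in[0,3]$.

For all small $\eps$, the path $\lambda_0\mapsto h_0$ therefore satisfies the hypotheses of Proposition \ref{shoot}. Let $h$ be the solution which that proposition provides. Then $f(x,t)=\eps h(x,\eps t)$ solves \eqref{muskat} and satisfies \eqref{rate} and \eqref{norms}. Its velocity is bounded by Lemma \ref{velocity}. Since $a$ is fixed, $\|f_0\|_{C^k}=\eps\|h_0\|_{C^k}<\eta$ when $\eps$ is small. \qed

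\begin{proof}[Proof of Corollary \ref{filmcor}]
Let $h^\eps$ be the solutions just found, with $a_0$ fixed and with maximal times $T_\eps\in[\sqrt{a_0},2\sqrt{a_0}]$. They are uniformly bounded in $C^3$ and uniformly Lipschitz in time. Along a sequence $\eps\to0$, we have $T_\eps\to T$ and $h^\eps\to h$ in $C([0,T'];C^2)$ for every $T'<T$. The parameter $\lambda_0$ converges along a further subsequence, so $h(\cdot,0)$ is smooth.

By \eqref{third}, $h$ is a weak solution of \eqref{film} with bounded $h_{xxx}$. It inherits \eqref{arate} and the bound $h\ge h(0,t)$. For $t<T$ the equation is thus uniformly parabolic with Lipschitz coefficients, and $h$ is smooth by parabolic regularity, as in \cite{BF}.
\end{proof}

\section{Pinch-off of a Drop}\label{sec.drop}

We now prove Theorem \ref{dropthm}. A drop is not thin everywhere, so we take $\eps=1$ and $\mu=\gamma=0$. The smallness of $h$ and $h_x$ near the neck will take the place of the smallness of $\eps$.

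\subsection{Coordinates}
Fix a smooth closed immersed curve, symmetric in both axes, which consists of the parabolas $y=\pm x^2$ in the strip $|x|\le2$ and of two embedded arcs that close them up outside the strip. Parametrize it clockwise and symmetrically by $\alpha\in\R/4\pi\mathbb Z$, with $\alpha=x$ on the upper parabola.

Choose a symmetric, outward, transversal vector field along the curve which is vertical on the parabolas. Move along the straight lines that it generates, and parametrize each line by swept area. This gives coordinates $\Xi(\alpha,s)$ on a collar $|s-h_*(\alpha)|<\eta_0$, with the fixed curve at $s=h_*(\alpha)$, such that
$$
\det\nabla\Xi=1,\qquad \Xi(\alpha,s)=(\alpha,s)\ \text{ for }|\alpha|\le2 .
$$
We take $\eta_0$ so small that the collar overlaps itself only in $|x|<1/2$, and that its end pieces stay in $|x|>1$.

A symmetric drop has boundary $\alpha\mapsto\Xi(\alpha,h(\alpha,t))$, where $h$ is even and $2\pi$-periodic. In $|x|\le1$ the drop is $\{|y|<h(x,t)\}$. We call its two parts in $|x|>1/2$ the lobes. Let $F=\phi+i\psi$, with $\psi$ odd in both $x$ and $y$. Since $\Xi$ preserves area and the first variation of length is the curvature, \eqref{drop} becomes
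$$
h_t+q_\alpha=0,\qquad \psi=q\quad\text{and}\quad \phi=P=\partial_\alpha(\ell_\xi)-\ell_h\quad\text{on }\partial\Omega .
$$
Here $\ell(\alpha,h,\xi)=|\Xi_\alpha+\xi\,\Xi_s|$, evaluated at $s=h$, and $\ell_{\xi\xi}=\ell^{-3}>0$. This is the structure of \eqref{sys} and \eqref{P}.

We impose \eqref{H} on $h$ as a function of $\alpha$, together with $\|h-h_*\|_\infty\le\eta_0/2$ and $a\le\delta^2$. Here $\delta>0$ is small and depends only on $M$. Outside $|x|\le\delta/2$ the drop is then a uniformly $C^{1,1}$ domain. Inside the drop we use $r=(a+x^2)^{1/2}$ with the Cartesian coordinate $x$.

\subsection{The Estimates}
We verify the results of Section \ref{sec.est} in this geometry.

\emph{The velocity.} We have $|\psi|\le\|q\|_\infty$ and $\|q\|_{C^2}\lesssim1$. The boundary gradient estimate \cite[Corollary 8.36]{GT} gives $|\nabla\psi|\lesssim1$ for $|x|\ge\delta$. In $|x|\le\delta$, the function $e=\psi-yq/h$ vanishes on $y=\pm h$ and has $|\Delta e|\lesssim1$. At $|x|=\delta$ it satisfies $|e|\lesssim h^2-y^2$. For small $\delta$ we have $\Delta(h^2-y^2)\le-1$, so $|e|\lesssim h^2-y^2$ throughout $|x|\le\delta$.

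It follows that $F'=q/h+O(r)$ on the boundary of the neck, and that $|F'|\lesssim1$ in $\Omega$. Hence $\|h_{\alpha\alpha\alpha}\|_\infty\lesssim1$. In the neck we get $h_{xxx}=q/h+O(r)$, which replaces \eqref{third}.

\emph{The vector field.} Let $b=iyw/h$ for $|x|\le1/2$. For $|x|\ge1$, let
$$
b=\chi_0(s-h_*(\alpha))\,w(\alpha,t)\,\Xi_s\quad\text{at the point }\Xi(\alpha,s),
$$
extended by zero away from the collar. The cutoff $\chi_0$ is supported in $(-\eta_0,\eta_0)$ and equals $1$ on $[-\eta_0/2,\eta_0/2]$. For $1/2\le|x|\le1$ both formulas give vertical fields, and we join them by an even cutoff in $x$.

On the boundary $b=\partial_t[\Xi(\alpha,h)]$. The field is everywhere tangent to the lines of constant $\alpha$, so $Db$ contains no $\alpha$-derivative of $w$. Thus the first line of \eqref{b} holds, and \eqref{dbar} is unchanged.

\emph{The first time derivative.} In the proof of Lemma \ref{first}, replace $yq_t/h$ by an extension of the boundary values $q_t$ which equals $yq_t/h$ for $|x|\le1/2$ and is uniformly Lipschitz on the lobes. Use the weight $h(\min\{|x|,\delta\},t)^{-j}\approx r^{-2j}$. Its gradient is supported in $|x|\le\delta$, where $|h_x|\le M\delta$. The term to be absorbed now carries this small factor, and we obtain the first two bounds of \eqref{DF}.

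Lemma \ref{trace} holds for functions $v$ which are even in $x$, such as $\re DF$. Indeed, the usual trace and Poincar\'e inequalities control $v-c$ in $L^2$ of the lobes and of their boundaries, with the same constant $c$ on both lobes. In the neck, let $\bar v$ be the vertical average, and let $\zeta_1$ be a cutoff supported in $|x|<1$ and equal to $1$ for $|x|\le1/2$. The Hardy inequality from the proof of Lemma \ref{trace}, applied to $\zeta_1(\bar v-c)$, controls the rest. We conclude as before that $\|w_{\alpha\alpha}\|_2\lesssim1$.

\emph{The second time derivative.} The computation \eqref{E1} allows $\ell$ to depend on $\alpha$. For $G=D^2F$, Green's formula reads $\int_\Omega\det\nabla G=2\int_\T P_{tt}z_t\,d\alpha$, and $\db G$ is estimated as before. The function $\im G$ vanishes on $y=0$. Therefore $\|q_{tt}\|_2^2\lesssim\int_\Omega|\nabla G|^2$, by vertical integration in the neck and by the trace and Poincar\'e inequalities on the lobes. This proves Proposition \ref{energy} for the drop.

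The proofs of Lemma \ref{boot} and Proposition \ref{shoot} use only these estimates and Theorem \ref{local}. They apply to the drop if we add $\|h_0-h_*\|_\infty\le\eta_0/4$ to \eqref{adm}. The bound $\|h-h_*\|_\infty\le\eta_0/2$ then persists, because $|w|\lesssim1$ and $t\le2\sqrt{a_0}$.

\subsection{Proof of Theorem \ref{dropthm}}
We use the data \eqref{data} with $\gamma=0$. For small $\delta_0$ they satisfy $\|h_0-h_*\|_\infty\le\eta_0/4$. We must check \eqref{adm} for the flow \eqref{drop}, with $K$ independent of $a$.

Let $S^m$ be the class of functions $v$ on $|x|\le\delta_0/2$ which satisfy $|\partial_x^jv|\le C_jr^{m-j}$ for all $j\ge0$, uniformly in $a$ and $\lambda_0$. Lemma \ref{odelemma} and repeated differentiation of \eqref{ode} give
\begin{equation}\label{symbols}
H-r^2\in S^3,\qquad W\in S^1,\qquad Q\in S^2,\qquad W'''\in S^{-1}.
\end{equation}
We say that a function is \emph{regular away from the neck} if all its derivatives are bounded, uniformly in $a$ and $\lambda_0$, on $|x|\ge\delta'$ for each $\delta'>0$.

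\begin{lemma}\label{lub}
Let $\varphi$ be harmonic in $\Omega_0$ and even in $x$ and $y$. Suppose that its boundary values $v$ are regular away from the neck and that $v'\in S^m$, where $m\in\{-1,0\}$. Then $\varphi$ is regular away from the neck, and
$$
\int_0^H\varphi_x\,dy-Hv'\in S^{m+4},\qquad \varphi_x(x,H)-v'\in S^{m+2},\qquad \varphi_y(x,H)\in S^{m+1}.
$$
\end{lemma}

\begin{proof}
Extend $v$ to $\Omega_0$ as $v(x)$ in the neck, and smoothly elsewhere. Since $\int H|v'|^2dx\lesssim1$, the extension has bounded Dirichlet integral. Its difference from $\varphi$ is then bounded in $H_0^1(\Omega_0)$, and local elliptic regularity gives the first claim.

In the neck let $\varphi_0=v(x)$, and define $\varphi_{j+1}$ by
$$
\partial_y^2\varphi_{j+1}=-\partial_x^2\varphi_j,\qquad \varphi_{j+1}(x,\pm H)=0 .
$$
By induction, for $j\ge1$ the function $\varphi_j$ is a polynomial in $y/H$ with coefficients in $S^{m+1+2j}$. The three claimed bounds therefore hold for each partial sum $\varphi_0+\dots+\varphi_J$.

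The remainder $e=\varphi-\varphi_0-\dots-\varphi_J$ vanishes on $y=\pm H$ and solves $\Delta e=-\partial_x^2\varphi_J=O(r^n)$, where $n=2J-2$. We have
$$
\Delta\big(r^n(2H^2-y^2)\big)=-2r^n+O(r^{n+2})\le-r^n
$$
where $r$ is smaller than a constant depending on $n$. Where $r$ is comparable to that constant or larger, $e$ is bounded. The maximum principle gives $|e|\lesssim r^{n+4}$. Schauder estimates on disks of radius comparable to $H\approx r^2$ then give $|\nabla^je|\lesssim r^{n+4-2j}$ up to the boundary. Since $J$ is arbitrary, the lemma follows.
\end{proof}

We write $S^m$ also for an unspecified member of that class. In the neck, the boundary value of $\phi$ at $t=0$ is
$$
P=H''(1+H'^2)^{-3/2}=H''-12x^2+S^3 ,
$$
so $P'=Q/H-24x+S^2\in S^0$. Since $q=\int_0^H\phi_x\,dy$, Lemma \ref{lub} and \eqref{symbols} give
$$
q=Q-24x(a+x^2)+S^4,\qquad w=W+24a+72x^2+S^3 .
$$
In particular $w-W\in S^2$ and $w'''-W'''\in S^0$. On $y=H$ we also have $\phi_x=Q/H+S^1$ and $\phi_y\in S^1$.

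The harmonic function $\phi_t$ has boundary values which are regular away from the neck. In the neck they are
$$
v=\big(w'(1+H'^2)^{-3/2}\big)'-w\phi_y,\qquad\text{so that}\qquad v'=W'''+S^0\in S^{-1}.
$$
We apply Lemma \ref{lub} again and use \eqref{ode}. This gives
$$
q_t=\int_0^H\phi_{tx}\,dy+w\phi_x(x,H)=HW'''+\frac{WQ}{H}+S^2=-x+S^2 .
$$
Hence $z=1+S^1$ in the neck, and both $w$ and $z$ are regular away from it.

The norms in \eqref{adm} are thus bounded independently of $a$, and
$$
a''(0)=1+O(\sqrt a),\qquad \lambda(0)=\lambda_0+O(\sqrt a).
$$
For small $a$, Proposition \ref{shoot} applies to the path $\lambda_0\in[0,3]$. It provides a drop whose maximal time $T$ is finite and whose neck satisfies \eqref{rate} and \eqref{norms}. The function $h$ is bounded in $C^3$ and Lipschitz in time, so it converges in $C^2$ as $t\to T$. The limit vanishes at $\alpha=0$ and is at least $\alpha^2/(2K)$ for $|\alpha|\le\pi$. The limiting curve therefore touches itself only at the origin. \qed

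\end{document}
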